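# Curvature measures of collapsing Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the behaviour of intrinsic volumes under Gromov–Hausdorff convergence with a lower sectional curvature bound, in all dimensions and degrees, allowing collapse and singular limits. The Lipschitz–Killing curvature measures converge as distributions. Their limits are determined by the limit space and the Euler characteristics of the collapsing fibres, and depend locally and linearly on the latter. This proves the limit formula conjectured by Alesker and Petrunin.

## 1. Introduction

### 1.1. Intrinsic volumes under a lower curvature bound

Weyl [W] discovered that the tube polynomial of a closed submanifold $M^n$ of Euclidean space is determined by the induced metric. Its normalized coefficients $V_k(M)$ are the total masses of the Lipschitz–Killing curvature measures
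$$\Lambda_{n-2j}=\frac{\langle R^jg^{n-2j}\rangle}{(2\pi)^j\,j!\,(n-2j)!}\,\mathrm{vol}.\tag{1.1}$$
Here we multiply double forms, $R=g^2/2$ on the unit sphere, $\langle S^n\rangle=n!\det S$, and $\Lambda_k=0$ for odd $n-k$.

Bernig, Faifman and Solanes [BFS] extended these measures, as distributions, to metrics of indefinite and changing signature, and proved their continuity in Hölder norms of high order. They also point to a far stronger continuity property, conjectured by Alesker in a joint project with Petrunin [A1]. It describes the limit of $V_k$ along any Gromov–Hausdorff convergent sequence with a lower sectional curvature bound.

For the volume, the conjecture is a theorem of Burago–Gromov–Perelman [BGP]. For the Euler characteristic it was proved by Fujioka [F1]. The total scalar curvature is bounded by Petrunin [P2], and converges in the absence of collapse by Lebedeva–Petrunin [LP]. Riemannian submersions and surfaces are treated in [A2] and [AKP]. A basic obstacle in general is that the integrand of (1.1) need not be non-negative when the sectional curvature is [Ge].

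### 1.2. Overview of the main results

Let complete connected manifolds $M_i$ of bounded dimension, with a common lower sectional curvature bound, converge to an Alexandrov space $X$.

**Definition 1.1.** The sequence has *Euler function* $F:X\to\mathbb Z$ if $\chi(B(p_i,r))\to F(p)$ whenever $p_i\to p$ and $r$ is small enough in terms of $p$.

A subsequence always has an Euler function. A compact $X$ is divided into finitely many *strata*, the main parts of its primitive extremal subsets [PP]. The function $F$ is constant on each of them, by a theorem of Petrunin proved in [F1, Appendix A].

**Theorem A (Limit formula).** *Let $X$ be a compact Alexandrov space. One can assign numbers $V_k(S)$, $k\ge0$, to its strata, with $V_0(S)=\chi_c(S)$ and $V_k(S)=\mathcal H^k(S)$ for $k\ge\dim S$, so that*
$$\lim_{i\to\infty}V_k(M_i)=\sum_SF(S)\,V_k(S)$$
*for every sequence of closed manifolds as above that converges to $X$ with Euler function $F$.*

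This is Conjecture 4.10 of [A1]. The first two items below are Conjectures 3.1 and 3.3.

**Corollary B.** *Consider closed connected $n$-manifolds with $\sec\ge\kappa$ and diameter at most $D$.*

i) *$|V_k(M)|\le C(n,\kappa,D)$.*

ii) *If $M_i\to X$ without collapse, then $V_k(M_i)$ has a limit which depends only on $X$.*

iii) *If $M_i\to X$ and $X$ is a closed Riemannian manifold, then $V_k(M_i)-\chi(F_i)V_k(X)\to0$, where $F_i$ is the fibre of Yamaguchi's fibration [Y].*

iv) *If $M_i\to X$ and $k>\dim X$, then $V_k(M_i)\to0$.*

These results come from a local theorem. Let $[\phi]_r=\sup|\phi|+r\|\phi\|_r$, where $\|\phi\|_r$ is the infimum of all $L$ such that
$$|d\phi|\le L,\qquad \pm\nabla^2\phi\le L(g/r-\nabla^2w)\quad\text{for some $w$ with }|dw|\le1.$$
Functions on one or several sequences converging to $X$ are *matched* if their norms $[\,\cdot\,]_1$ are locally bounded and they converge locally uniformly to the same function on $X$. Smooth functions of finitely many smoothed squared distances are examples.

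**Theorem C (Local statement).** *Consider complete manifolds of dimension at most $n$ with $\sec\ge-1$.*

i) *If $\phi$ is supported in a ball of radius $r\le1$, then $\left|\int\phi\,d\Lambda_k\right|\le C(n)\,r^k[\phi]_r$.*

ii) *Let finitely many pointed sequences $M_i^\alpha$ converge to $X$ with Euler functions $F^\alpha$. Suppose that $\sum c_\alpha F^\alpha=0$ on an open set $\Omega$, for some $c_\alpha\in\mathbb R$. Then*
$$\sum_\alpha c_\alpha\int_{M_i^\alpha}\phi_i^\alpha\,d\Lambda_k\longrightarrow0$$
*for all matched functions whose supports accumulate in a compact subset of $\Omega$.*

We do not bound the total variation of $\Lambda_k$, and we do not treat the compactifications proposed in [A1, §§5–6]. Theorem A determines the sums $\sum F(S)V_k(S)$, but not necessarily each $V_k(S)$.

Let us describe the proof. By Weyl's principle, if $g=g_c+d\Phi^2$, then the curvature integrals of $g$ are averages of similar integrals of $g_c$. We cover the manifold by long thin cells on which squared distances are Euclidean up to $H^2$. Subtracting the flat part leaves a metric $g_c$, that of a spacelike graph in a pseudo-Riemannian product. In this metric the cell has size $H$ and satisfies a weak lower curvature bound.

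A cell with axes $\ell_a$ enters with weight $\prod H/\ell_a$, and we show that the total weight is $O(H^{-\epsilon})$. On each cell the curvature integral reduces to integrals over level sets of $\Phi$, with an error of $H^{1/4}$ times the weight. An induction then leaves only Euler characteristics.

Several ingredients are borrowed. The integrals of Section 2.3 are versions of those of Mathai–Quillen [MQ] and Adler–Taylor [AT]. Induction over level sets is the method of [P2], and our use of annuli follows Gromov [Gr]. The covering is modelled on the economic cap covering of convex bodies [BL]. It uses Perelman's concave functions [Pe], the posterior mean identity of Diaconis–Ylvisaker [DY], and an auxiliary Monge–Ampère equation as in Serre's compensated integrability [S].

### 1.3. Plan of the paper

Sections 2 and 3 introduce the integrals and the class of metrics. The covering is constructed on the limit space in Section 4 and iterated in Section 5. Uniform bounds are proved in Section 6, and the limits are identified in Section 7.

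## 2. Background

### 2.1. Some terminology

Manifolds and functions on them are smooth. Manifolds need not be complete unless this is stated. Outside Sections 4 and 7, $C$ denotes constants depending only on $n$.

For symmetric 2-tensors, $|S|\le A$ means $-A\le S\le A$. In inequalities, $R$ stands for $R(u,v,v,u)$, and $\det_2S=S(u,u)S(v,v)-S(u,v)^2$. If $|S|,|S'|\le A$, the polarization satisfies $|\det_2(S,S')|\le\det_2A$. On non-negative tensors, $\det_2$ is superadditive.

Let $g'=g+\mathsf S(dt,dt)$, where $t$ is vector valued and $\mathsf S$ is a constant invertible symmetric matrix, possibly indefinite. With $\mathsf N=(\mathsf S^{-1}+\langle dt,dt\rangle)^{-1}$, the Gauss equations of the graph of $t$ read
$$\begin{gathered}|df|'^2=|df|^2-\mathsf N(\langle df,dt\rangle,\langle df,dt\rangle),\qquad \nabla'^2f=\nabla^2f-\mathsf N(\langle df,dt\rangle,\nabla^2t),\\ R'=R+\sum\mathsf N^{ab}\det{}_2(\nabla^2t_a,\nabla^2t_b).\end{gathered}\tag{2.1}$$

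### 2.2. Comparison geometry

We use the following standard facts for curvature $\ge-1$; see [BGP, P1].

**(A1)** For points at mutual distances at most $\ell\le1$, the Euclidean hinge and median comparisons hold for squared distances with error $O(\ell^4)$.

**(A2)** For $p\in X$ there is $r_p>0$ such that every $y\ne p$ in $\bar B(p,r_p)$ admits $y'$ with comparison angle $\tilde\angle pyy'>3$. Hence, on any fixed annulus of outer radius $r_p$ and for large $i$, all directions to $p_i$ are within $0.3$ of each other. Inclusions of the corresponding balls are homotopy equivalences. By the local form of Gromov's theorem [Gr], their total Betti number is at most $C$.

**(A3)** Regular points, whose tangent cones are Euclidean, are dense. Every point has arbitrarily small compact convex neighbourhoods with dense interior. If $\dim X>0$, then near every point there are $c>0$ and a distance map $\Psi=(d_{q_1},\dots,d_{q_N})$ with the following property. For every unit tangent vector and any choice of directions to the $q_a$, one of these makes an angle with $|\cos|\ge c$ with the vector. This is the counting step in [Pe, 3.6] and [P1, 7.1.1].

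**(A4)** On a manifold, distance functions and their squares can be smoothed with arbitrarily small loss in the upper Hessian bound. The new gradients are close to the convex hulls of the old ones at a nearby point [GW]. We do this tacitly.

Suppose that $A\subset B\subset A'\subset B'$, and that $A\subset A'$ and $B\subset B'$ are homology equivalences. Then all four sets have the same homology. We call this *interleaving*. It shows that $\chi(B(p_i,r))$ in (A2) is unchanged, for large $i$, by small perturbations of $p$ and $r$. A diagonal argument over countably many balls therefore gives Euler functions for pointed sequences as well.

### 2.3. Morse integrals

A *profile of class $L$* is a function $P$ on $[0,\infty)$ which vanishes on $[1,\infty)$ and satisfies $|P^{(l)}|\le2^{l^2}L^{l+1}$ for all $l$. There are profiles with $P(0)\ne0$. Define the profile $P_N$ by
$$\int_{\mathbb R^N}P_N(s+\tfrac12|\xi|^2)\,d\xi=P(s).$$
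Thus $P_2=-P'/2\pi$, $(P_a)_b=P_{a+b}$, and $P_1$ is an integral of $P_2$. For $L\ge2$, $j\le n$ and $a\ge0$, the function $P_j(\cdot+a)$ and its derivative have class $L^C$.

Let $y:(U^n,g)\to\mathbb R^N$ be an isometric embedding, $W$ a function, and $W_\xi=W+\xi\cdot y$. For compactly supported $\phi$ and symmetric tensors $S_1,\dots,S_k$, put
$$Z(g,W,P;\phi)[S_1,\dots,S_k]=\iint\phi\,P_N(\tfrac12|\xi|^2)\,\delta(\partial W_\xi)\ \partial_{s_1}\cdots\partial_{s_k}\big|_{0}\det\Big(\partial^2W_\xi+\sum s_aS_a\Big)\,d\xi\,dx.$$
This is written in local coordinates $x$ and is independent of them. We call $k$ the *degree*.

**Lemma 2.1.** i) *The integral is independent of $y$ and equals*
$$\sum_j\int_U\phi\,P_{n-2j}(\tfrac12|dW|^2)\,\frac{\langle R^j(\nabla^2W)^{n-k-2j}S_1\cdots S_k\rangle}{(2\pi)^j\,j!\,(n-k-2j)!}\,\mathrm{vol}.$$
*In particular $Z(g,0,P;\phi)=P(0)\int\phi\,d\Lambda_0$, and points with $|dW|\ge2$ do not contribute.*

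ii) *If $g=g_c+d\Phi^2$ with $\Phi:U\to\mathbb R^j$, then, with any insertions $S_a$,*
$$Z(g,W,P;\phi)=\int_{\mathbb R^j}Z\big(g_c,W+\xi\cdot\Phi,P_j(\cdot+\tfrac12|\xi|^2);\phi\big)\,d\xi.$$

iii) *If $x:U\to\mathbb R^k$ is a submersion with level sets $U_t$, then, with any further insertions,*
$$\int_{\mathbb R^k}Z(g,W+\zeta\cdot x,P;\phi)[dx_1^2,\dots,dx_k^2]\,d\zeta=\int_{\mathbb R^k}Z(g|_{U_t},W,P;\phi)\,dt.$$

iv) $\frac{d}{ds}Z(g,W+su,P;\phi)=-Z(g,W+su,P;1)[d\phi\,du]$.

v) *Let $\phi=1$ on a compact domain $D$. Suppose that $|dW|\ge2$ on $\operatorname{supp}\phi\setminus D$, and that the outer normal derivative of $W$ on $\partial D$ is at least 2. Then $Z(g,W,P;\phi)=P(0)\chi(D)$.*

*Proof.* i) The delta function fixes the tangential part of $\xi$. Averaging over spheres in the normal space gives the formula, by Weyl's lemma [W] and the Gauss equation. The constants can be read off from $P=e^{-s}$.

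ii) Embed $g_c$ by $y_c$, and use $y=(y_c,\Phi)$.

iii) In coordinates $(x,x')$ the mixed determinant is that of the $x'$-block, and $\int\delta(\partial_xW_\xi+\zeta)\,d\zeta=1$.

iv) The cofactor matrix of a Hessian is divergence free. Hence the variation of $\delta(\partial W_\xi)\det\partial^2W_\xi$ is the divergence of $\delta(\partial W_\xi)\operatorname{cof}(\partial^2W_\xi)\,\partial u$.

v) The integral over $U$ counts the critical points of $W_\xi$ in $D$ with signs. Apply the Poincaré–Hopf theorem. ∎

## 3. Patches, frames and cells

### 3.1. A weak lower curvature bound

A *majorant of scale $r$ and slope $\eta$* is a non-negative tensor $A=\lambda g-\nabla^2w$ with a constant $0\le\lambda\le1/r$ and $|dw|\le\eta$. We may increase $\lambda$ to $1/r$ whenever convenient. Let $\|f\|_A$ be the least $L$ with $|df|\le L$ and $|\nabla^2f|\le LA$.

**Definition 3.1.** Let $L\ge2$ and $\eta\le\frac12$. A triple $(U,g,\phi)$ is an *$(L,\eta)$-patch of scale $r$* if $[\phi]_r\le L$ and, for some $\rho\in[r/L,r]$:

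- $R\ge-\det_2A$ for a majorant $A$ of scale $\rho$ and slope $\eta$;
- $\operatorname{supp}\phi$ is covered by at most $L$ balls of radius $\rho$ whose tenfold enlargements are relatively compact.

**Lemma 3.2.** *In a patch, a partition of unity divides $\phi$ into at most $CL$ functions of the following kind. Each is supported in a ball $\bar B(o,H)$, with $H=\rho/C$, of a complete manifold $(M',\gamma)$ with $\sec\ge-H^{-2}$. The ball $B(o,4H)$ is identified with a subset of $U$, and on it*
$$g=\psi\gamma-4\,dw^2,\qquad \psi=e^{-32w/\rho},\qquad |\nabla^2_\gamma f-\nabla^2f|\le C|df|(A+g/\rho).$$
*Moreover $A+g/\rho\le CB$ for a $\gamma$-majorant $B\ge\gamma/2H$ of scale $H$ and slope 1. The metrics $g,\gamma$ and their norms $[\,\cdot\,]_s$, $s\le H$, agree up to a factor $C$.*

*Proof.* Rescale so that $\rho=1$ and $A=g-\nabla^2w$, and let $w$ vanish at the centre of a covering ball. For $g_1=g+4dw^2$, the number $\mathsf N$ in (2.1) lies in $[2,4]$. On an orthonormal pair, $\det_2\nabla^2w=\det_2A-\operatorname{tr}A+1$, where the trace is taken over their plane. Therefore
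$$\sec_{g_1}\ge-4\operatorname{tr}A,\qquad-\nabla^2_{g_1}w\ge\tfrac12A-g.$$
The conformal change formula now gives $\sec\ge-C$ for $\gamma=e^{32w}g_1$. It also gives the bound on the connections, and $A\le C\gamma-2\nabla_\gamma^2w$. These two bounds imply the equivalence of norms.

To complete a small ball, use the conformal device of [Ho]. Replace $\gamma$ by $\beta(u)^{-2}\gamma$ on $\{\beta(u)>0\}$. Here $u$ is the squared distance from the centre, and $\beta$ is non-increasing, equals 1 at first, and then reaches a simple zero. The upper bound on $\nabla^2u$ keeps the curvature bounded below. Volume doubling and distance cutoffs provide the partition of unity. ∎

In particular, covering balls may be subdivided at polynomial cost.

### 3.2. Level sets

A *frame of scale $\rho$ and slope $\delta$* is a map $x:U\to\mathbb R^k$ with $\frac12\le\langle dx,dx\rangle\le2$ and $|\nabla^2(a\cdot x)|\le|a|A'$ for all $a$. Here $A'=g/\rho-\nabla^2w'$ is a majorant of slope $\delta$.

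**Lemma 3.3.** *Let $x$ be a frame of scale $\rho$ and slope $\delta\le1/C$ on an $(L,\eta)$-patch. Then each level set $U_t$ is an $(L^C,\eta+C\delta)$-patch, and restriction increases norms by at most a factor $L^C$.*

*Proof.* The second fundamental form of $U_t$ is bounded by $2A'$. Hence intrinsic and ambient Hessians of $f$ differ by at most $2|df|A'$. Taking $f=w'$ shows that $A'$ is bounded by an intrinsic majorant of slope $2\delta$. The Gauss equation gives the curvature bound $-\det_2(A+CA')$, and the assertion on norms follows as well.

It remains to compare intrinsic and ambient balls. For $\beta\le\rho/C$, consider the flow of
$$V_s=-\sum(x_a-t_a)\nabla x_a+\beta e^{-s/4}\nabla w',\qquad s\ge0.$$
It preserves the condition $|x-t|\le\beta e^{-s/4}$. Under that condition, $\langle\nabla_vV_s,v\rangle\le\beta e^{-s/4}|v|^2/\rho$. The flow therefore converges to a map
$$\pi_\beta:\{|x-t|\le\beta\}\to U_t\tag{3.1}$$
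which moves points by at most $C\beta$ and stretches curves by at most $e^{4\beta/\rho}$. For $p\in U_t$, the same estimate shows that $\beta\mapsto\pi_\beta(p)$ is a $C$-Lipschitz path in $U_t$ starting at $p$. Projecting geodesics, we find that short distances in $U_t$ are at most $C$ times the ambient ones. ∎

### 3.3. Subtracting a flat metric

**Definition 3.4.** A *cell* $c$ in $(U,g)$, of height $H\le1$, constant $L$ and slope $\eta$, is an $(L,\eta)$-patch $(V,g_c,\phi_c)$ of scale $H$, with majorant $A_c$, on an open subset $V\subset U$. It is equipped with a map $\Phi:V\to\mathbb R^j$, $j\le n$, and numbers $1\le\lambda_a\le LH^{-1/2}$, such that $g=g_c+d\Phi^2$ and
$$|\nabla_c^2f-\nabla^2f|\le|df|_c\,A_c\quad\text{for all }f,\tag{3.2}$$
$$|\zeta|_c/L\le|d(\zeta\cdot\Phi)|_c\le\|\zeta\cdot\Phi\|_c\le L|\zeta|_c\quad\text{for all }\zeta\in\mathbb R^j.\tag{3.3}$$
Here $|\zeta|_c^2=\sum\lambda_a^2\zeta_a^2$, and $\|\cdot\|_c$ is formed with $g_c$ and $A_c$.

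The *weight* of the cell is $\mathrm{wt}(c)=\prod\lambda_a^{-1}$. A function $f$ is *adapted* if $f=b\cdot\Phi+e$ with a constant vector $b$ and $|b|,\|e\|_c\le L$.

By (3.3), the weight equals $\mathrm{vol}_{g_c}/\mathrm{vol}_g$ up to a factor $L^C$, and $g\le L^Cg_c/H$. Applying (3.2) to a function and to the potential of its majorant, we get
$$[f]_{g_c,H}\le L^C[f]_{g,1}.\tag{3.4}$$

## 4. A covering of the limit space

**Proposition 4.1.** *Let $\epsilon,\theta>0$. Let $(M_i,o_i)\to(X,o)$ be complete, of dimension at most $n$, with $\sec\ge-1$. Let $A_i=g_i-\nabla^2w_i$ be majorants of slope 1 on $B(o_i,2)$, with $w_i\to w$.*

*For large $i$ there are finitely many cells in $B(o_i,2)$ with $\sum\phi_c=1$ on $\bar B(o_i,1)$. Their slopes and heights are at most $\theta$, their constants are at most $H_c^{-\epsilon}$, and*
$$\sum_c\mathrm{wt}(c)H_c^\epsilon\le\theta.$$
*Every $f$ with $\|f\|_{A_i}\le1$ is adapted to every cell.*

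*The heights and the $\lambda_a$ are independent of $i$, and the functions $\Phi,\phi_c$ are matched. If $f_i\to f$, the vector $b$ can be taken to depend only on $f$. Finitely many sequences converging to $X$ can be treated with the same data.*

For several sequences, let $w$ be the sum of their limit potentials. Everything said about $w$ below applies to each summand. If $X$ is a point, one cell with $j=0$ suffices, so assume $\dim X>0$.

### 4.1. Concave systems

A *concave system* consists of a convex set $K\subset B(o,2)$ and a distance map $\Psi:K\to\mathbb R^N$ as in (A3), together with a function $u=u^0(\Psi)+\tau w$. Here $u^0$ is a polynomial, and $\tau>0$ is small in terms of $N$, the constant in (A3), and $\operatorname{Lip}w$. We require that for $|\xi|\le1$, both $u_\xi=u+\xi\cdot\Psi$ and $u_\xi-\tau w$ have second derivative at most $-1$ along unit speed geodesics.

A *core* is the compact set of points which maximize some $u_\xi$ with $|\xi|\le\frac18$ and have at least a given positive distance from $X\setminus K$.

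**Lemma 4.2.** *Countably many cores cover $B(o,2)$.*

*Proof.* Given $x$, take a map from (A3). Adjoin distances to points of a fixed countable dense set, so that the directions from $x$ to the $q_a$ are $\pi/4$-dense. Consider
$$f_a=T\Psi_a+2\sum_b\Psi_b-T'|\Psi-z_0|^2+\tau w$$
on a set $K$ where $2T'|\Psi-z_0|\le1$. For large $T$, independently of $T'$, every direction at $x$ decreases some $f_a$.

By (A3), $|\Psi'|\ge c$ almost everywhere along geodesics. If we take $T'$ large and then $K$ small, all $f_a+\xi\cdot\Psi$ are therefore as concave as we wish. So $\min_a(f_a-f_a(x))\le0$ on $K$. Separating convex sets in $\mathbb R^N$ gives a convex combination of the $f_a$ which is maximal at $x$. Round its linear coefficients up to nearby rationals, and absorb the difference in $\xi$. All choices can be made from countable families. ∎

Fix a core, and let $\mathcal Z$ be its image under $\Psi$. For the rest of this section, constants may depend on the core, but not on the small parameter $h$. Put
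$$v_0(z)=\min_{x\in K}\big(|z-\Psi x|-u(x)\big)=\min_{x\in K}\max_{|\xi|\le1}\big(\xi\cdot z-u_\xi(x)\big).$$
This function is convex and 1-Lipschitz, and $\min(v_0-\xi\cdot z)=-\max u_\xi$ for $|\xi|\le1$. At each point of $\mathcal Z$ it has a subgradient of norm at most $\frac18$. Choose a Borel map $z\mapsto x(z)$ with countably many values, where $x(z)\in K$ is a regular point within $h$ of a minimizer.

A *section* is a set $S=\{v_0-\xi\cdot z\le\min+Ch\}$ with $|\xi|\le1-\sigma$. The constant $\sigma=\sigma(N)$ is fixed in Lemma 4.4. Write $S(r)=\{y\in K:\operatorname{dist}(\Psi y,S)\le r\}$, and similarly for other subsets of $\mathbb R^N$.

**Lemma 4.3.** *Let $S$ be a section and $h\le r\le\sqrt h$.*

i) *For $z\in S$ we have $\Psi x(z)=z+O(h)$. The set $S(r)$ has diameter $O(\sqrt r)$, and $d(y,y')\le C(|\Psi y-\Psi y'|+r)$ on it. Along geodesics joining its points, $\Psi$ and $w$ are affine up to $O(r)$.*

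ii) *If $z\pm E\subset S$ and $0\in E$, then on $(z+E)(r)$*
$$\log_{x(z)}y=T_z(\Psi y-z)+O(r),$$
*where $T_z$ is a bounded linear map depending only on $x(z)$. On this set, $w$ is an affine function of $\Psi$ with bounded slope, up to $O(r)$.*

*Proof.* i) A minimizer $x$ for $z\in S$ satisfies $\sigma|z-\Psi x|+\max u_\xi-u_\xi(x)\le Ch$.

Along any geodesic, $\sigma|\Psi''|\le-u_\xi''$. Suppose that $u_\xi$ oscillates by $\omega$ on $[yy']$, parametrized by $[0,1]$. Then $\Psi$ is affine up to $\omega/\sigma$, and $\Psi'=\Psi y'-\Psi y+O(\omega/\sigma)$ on the middle third. By (A3), $c\,d(y,y')\le|\Psi y-\Psi y'|+O(\omega/\sigma)$.

If $u_\xi(y)\ge\max u_\xi-Cr$, then $\omega\le Cr+C|\Psi y-\Psi y'|+\tau\operatorname{Lip}(w)\,d(y,y')$. Since $\tau$ is small, the distance inequality follows for every $y'\in K$. Applied with $y=x(z)$, it shows that $u_\xi\ge\max u_\xi-Cr$ on $S(r)$. The remaining assertions follow from the strict concavity of $u_\xi$ and the concavity of $u_\xi-\tau w$.

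ii) Write $x=x(z)$ and $\Psi y=z+e+O(r)$ with $e\in E$, and let $y'=x(z-e)$. By i), the midpoint of $[yy']$ is within $Cr$ of $x$. By (A1),
$$|\log_xy+\log_xy'|^2\le2d^2(x,y)+2d^2(x,y')-d^2(y,y')+Cr^2\le Cr^2.$$
Let $f$ be $w$ or a component of $\Psi$, and let $l_f$ be a linear supergradient of $f$ at $x$. Then $l_f(\log_xy)\ge f(y)-f(x)-Cr$, and likewise for $y'$. In the sum of these two inequalities both sides are $O(r)$. So each is an equality up to $O(r)$. By (A3), $l_\Psi$ has a bounded left inverse $T_z$. ∎

### 4.2. The average comparison defect

Put $m=\lceil\log^2h\rceil$. Let $v=v_0+v'$, where $v'$ is convex and $\sigma$-Lipschitz, and set
$$\mathcal M(z)=\{y:\ v(z+y)+v(z-y)-2v(z)\le h\}.$$
This symmetric convex body contains the ball $B_{h/3}$, and it shrinks when a convex function is added to $v$. On $z+\mathcal M(z)$, each of $v,v_0,v'$ is within $h$ of its supporting affine functions at $z$. It follows that $\mathcal M$ is *slowly varying*: $\mathcal M(z')$ and $\mathcal M(z)$ agree up to a factor 4 if $z'\in z+\frac18\mathcal M(z)$.

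Let $\mu_\xi$ be the probability measure proportional to $e^{(\xi\cdot z-v(z))/h}dz$, when it exists. Denote its mean by $\bar z_\xi$ and its covariance ellipsoid by $E_\xi$. The map $\xi\mapsto\bar z_\xi$ is a diffeomorphism onto $\mathbb R^N$ with differential $\operatorname{Cov}(\mu_\xi)/h$.

A log-concave density with mean $\bar z$ and covariance ellipsoid $E$ is comparable on $\bar z+cE$ both to its maximum and to $1/|E|$. It decays exponentially in the norm defined by $E$ [LV]. Hence $E_\xi\asymp\mathcal M(\bar z_\xi)$. If $|\xi|\le1-2\sigma$, then $\bar z_\xi+cE_\xi$ lies in a section. To see this, split $\xi$ into subgradients of $v_0$ and $v'$ at the mode of $\mu_\xi$.

**Lemma 4.4.** *If $\sigma(N)$ is small, $z\in\mathcal Z$ and $s\le1/m$, then $\{\xi:\bar z_\xi\in z+s\mathcal M(z)\}$ lies in $B_{1-3\sigma}$ and has volume $\asymp(sh)^N/|\mathcal M(z)|$.*

*Proof.* The volume follows from the Jacobian. For the inclusion, let $|\xi|\ge\frac12$, $e=\xi/|\xi|$ and $a=1+\sigma-|\xi|>0$. The function $v-\xi\cdot z$ is within $Ch$ of its minimum on $z+c\mathcal M(z)$, and has slope at most $a$ in direction $e$. Thus $he/a\in C\mathcal M(z)$. Starting from $z$ in direction $-e$, the same function has slope at least $\frac14$. Since $\mathcal M(z)$ is symmetric, $h/a\le Ch$, where $C$ depends only on $N$. ∎

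Let $z_1,z_2,z_3$ be independent, each the average of $m$ independent samples of $\mu_\xi$. Write $x_a=x(z_a)$ and $\iota=\log_{x_1}$, and define
$$D(y,y')=|\iota y-\iota y'|^2-d^2(y,y').$$

**Lemma 4.5.** $\displaystyle\int_{B_{1-3\sigma}}\mathbb E_\xi|D(x_2,x_3)|\,d\xi\le Ch^2$, *uniformly in $v'$.*

*Proof.* Let $\pi\ge0$ be a cutoff which equals 1 on $B_{1-3\sigma}$ and is supported in $B_{1-2\sigma}$. With $T=T_{z_1}$, write
$$\iota x_a=s_a+e_a,\qquad s_a=T(z_a-z_1).$$
Outside an event of probability $Ce^{-cm}$, all $z_a$ lie in $\bar z_\xi+\frac c3E_\xi$. Then $e_a=O(h)$ by Lemma 4.3, and $D\ge-Ch^2$ by (A1). All moments of the $z_a$ are bounded, so the exceptional event is negligible. It therefore suffices to bound $\int\pi\,\mathbb ED$.

By symmetry, $\mathbb E\,d^2(x_2,x_3)=\mathbb E|\iota x_2|^2$. Consequently
$$\begin{aligned}\mathbb ED&=\mathbb E\big[|\iota x_2|^2-2\langle\iota x_2,\iota x_3\rangle\big]=\mathbb E\langle s_2+2e_2,\ s_2-2s_3\rangle+O(h^2)\\&=\mathbb E\langle s_2+2e_2,\ T(z_1+z_2-2\bar z_\xi)\rangle+O(h^2).\end{aligned}$$
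The density $p_\xi$ of $z_a$ satisfies $\nabla_\xi p_\xi=\frac mh(z-\bar z_\xi)p_\xi$. Neither $T$ nor $s_2+2e_2$ depends on $\xi$. Integrating by parts in $\xi$ gives
$$\int\pi\,\mathbb ED=-\frac hm\int\mathbb E\langle s_2+2e_2,\,T\nabla\pi\rangle+O(h^2).$$
The term with $e_2$ is $O(h^2)$. In the other term, average over $z_2$ and integrate by parts once more:
$$\int\mathbb E\langle T(\bar z_\xi-z_1),\,T\nabla\pi\rangle=\frac hm\int\mathbb E\operatorname{tr}(T^*T\,\nabla^2\pi)=O(h).\qquad∎$$

Put $r_0=m^{2N}h$ and $H=mr_0$. Call a set $E\subset\mathbb R^N$ *flat* if there is a map $\iota$ from $K$ to a Euclidean space with the following property. For $r_0\le r\le H$, on the set $E(r)$,
$$d^2(y,y')=|\iota y-\iota y'|^2+O(r^2),$$
and $\iota$ and $w$ are affine functions of $\Psi$ with bounded slope, up to $O(r)$. Subsets of flat sets are flat.

**Lemma 4.6.** *Let $\mathcal Z_0$ be a maximal $h^2$-separated subset of $\mathcal Z$. One can choose $v'$ so that $z+\mathcal M(z)/m$ is flat for all $z\in\mathcal Z_0$.*

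*Proof.* We first claim that $z+\mathcal M(z)/m$ is flat if it contains a point $\bar z_\xi$ with $\mathbb E_\xi|D|\le r_0^2$.

The law of $z_a$ is log-concave with covariance ellipsoid $E_\xi/\sqrt m$. We can therefore find $z_1$ and the vertices $z_p$ of a simplex, all in $\bar z_\xi+cE_\xi/\sqrt m$, with two properties. Points of $z+\mathcal M(z)/m$ have barycentric coordinates at least $c$, and $|D|\le Cr_0^2$ for all pairs of the points $p=x(z_p)$.

Let $y\in(z+\mathcal M(z)/m)(r)$. By Lemma 4.3 there are weights $t_p\ge c$ with $\sum t_p\iota p=\iota y+O(r)$. The Lang–Schroeder inequality [LS] and (A1) give
$$2\sum t_pd^2(p,y)\ge\sum t_pt_qd^2(p,q)-Cr^2.$$
Subtracting the corresponding Euclidean identity yields $2\sum t_pD(p,y)\le\sum t_pt_qD(p,q)+Cr^2$. Since every $D$ is at least $-Cr^2$, we obtain $D(p,y)=O(r^2)$. Now adjoin a second such point $y'$ to the points $p$, with a small fixed weight, and repeat. This gives $D(y,y')=O(r^2)$ and proves the claim.

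Next let $\mathcal Z'\subset\mathcal Z_0$. By Alexandrov's solution of the discrete Monge–Ampère equation, there is a convex $1/m$-Lipschitz function $v'$ whose subdifferentials at the points of $\mathcal Z'$ divide $B_{1/m}$ into equal volumes. Call $z\in\mathcal Z'$ *bad* if $z+\mathcal M(z)/m$ is not flat. Choose a maximal family of bad points $z_l$ for which these sets are disjoint. By the claim and Lemmas 4.4 and 4.5,
$$\sum_l(h/m)^N/|\mathcal M(z_l)|\le Ch^2/r_0^2=Cm^{-4N}.$$
By slow variation, the sets $z_l+\frac12\mathcal M(z_l)$ cover all bad points. The image of such a set under $\partial v'$ lies in a translate of $4h$ times the polar body of $\mathcal M(z_l)$. Its volume is therefore at most $Ch^N/|\mathcal M(z_l)|$. So the proportion of bad points is at most $Cm^{-2N}<\frac12$.

Repeat with the set of bad points. After $O(|\log h|)$ rounds none remain. The sum of the functions $v'$ is $\sigma$-Lipschitz for small $h$, and it has the required property. ∎

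### 4.3. Proof of Proposition 4.1

*Cutoffs.* Choose a maximal family $z_c\in\mathcal Z_0$ for which the sets $z_c+\mathcal M(z_c)/m^2$ are disjoint. By Lemma 4.4,
$$\sum_ch^N/|\mathcal M(z_c)|\le m^C.\tag{4.1}$$
Let $E$ be the John ellipsoid of $\mathcal M(z_c)/m$, with semi-axis vectors $e_a$. Their lengths lie between $h/Cm$ and $C\sqrt h$. Choose standard cutoffs on multiples $z_c+CE/m$ such that the interiors of the sets where they equal 1 cover $\mathcal Z$. By slow variation, each support meets boundedly many others, all of comparable shape. Let $\psi_c$ be the pull-backs of these cutoffs by $\Psi$.

*The metric.* Fix $c$ and put $\delta=m^{-1/2}$ and $r=\delta H$. For large $i$, let $V\subset M_i$ be the set near $K$ on which $\Psi\in z_c+\delta(E+B_H)$. Lift the points $p_a^\pm=x(z_c\pm e_a)$ to $M_i$, and put $u_p=d_p^2/2$.

For $x\in V$ there is $\tau^0\in\mathbb R^N$ with $|\tau^0|\le\delta$ such that the weights $t_a^\pm=\frac1{2N}\pm\frac12\tau_a^0$ satisfy $\sum t_p\Psi p=\Psi x+O(r)$. By (A1),
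$$\langle du_p,du_q\rangle\le u_p+u_q-\tfrac12d^2(p,q)+Cr^2.$$
Sum with weights $t_pt_q$. The left side becomes non-negative, and by flatness the right side becomes $O(r^2)$. Therefore
$$\langle du_p,du_q\rangle=u_p+u_q-\tfrac12d^2(p,q)+O(r^2),\qquad\Big|\sum t_p\,du_p\Big|=O(r).\tag{4.2}$$
The same holds if some gradients are replaced by $-\log_xp$. In particular $\nabla u_p=-\log_xp+O(r)$.

Let $\bar u$ be the mean of the $u_p$, let $y_a=\frac12(u_a^--u_a^+)$, and put $b_a=\frac12(\iota p_a^+-\iota p_a^-)$. After adding constants to the $y_a$, (4.2) gives
$$\langle dy_a,dy_b\rangle=\langle b_a,b_b\rangle+O(r^2),\qquad\langle d\bar u,dy\rangle=y+O(r^2),\qquad|d\bar u-\tau^0\cdot dy|=O(r).\tag{4.3}$$
Also $|\nabla^2y_a|\le CB$, where $B=(1+Cr)g-\nabla^2\bar u\ge0$.

Rotate the indices so that the $b_a$ are orthogonal, and retain only those with $|b_a|\ge H$. There are at most $n$ of them, and (4.3) remains valid. Define
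$$\lambda_a=|b_a|/H,\qquad\Phi_a=(|b_a|^2+H^2)^{-1/2}y_a,\qquad g_c=g-d\Phi^2.$$
In (2.1) we have $\mathsf N=-(H^2+O(r^2))^{-1}$. Hence $g_c$ is a metric, $g\le g_c/H$, and
$$\begin{gathered}|df|_c\asymp|df|+|\langle df,dy\rangle|/H,\qquad|\nabla_c^2f-\nabla^2f|\le C|df|_cB/H,\\ R_c\ge-\det{}_2(g+CB/H).\end{gathered}\tag{4.4}$$

Put $s=\bar u-\frac12|\Phi|^2$ and $\tau_a=y_a/(|b_a|^2+H^2)$, so that $ds=d\bar u-\tau\cdot dy$. From (4.3) we get $\tau_a-\tau_a^0=O(r/|b_a|)$. It follows that $|ds|=O(r)$ and $\langle ds,dy\rangle=H^2\tau+O(r^2)$. Thus $|ds|_c=O(\delta H)$. Moreover,
$$g_c-\nabla^2s=g-\nabla^2\bar u+\tau\cdot\nabla^2y\ge\tfrac12B-Cg_c.$$
By (4.4), this implies $B/H\le Cg_c/H-\nabla_c^2(4s/H)$. The right side is a majorant of slope $O(\delta)$. A constant multiple of it gives the curvature bound, (3.2) and (3.3).

*Adapted functions.* Enlarge $A_i$ to a majorant $A$ which also bounds $g$, $\nabla^2w_i$ and $\nabla^2\Psi$. Its potential $w'$ is still an affine function of $\Psi$ up to $O(r)$. Along $[xp]$, parametrized by $[0,1]$,
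$$0\le\int_0^1(1-t)A\,dt=w'(x)-w'(p)+dw'(\log_xp)+O(r).$$
The sum with weights $t_p$ is $O(r)$, so each term is $O(r)$. For $\|f\|_A\le C$, Taylor's formula now gives, in the unrotated indices,
$$\langle df,dy_a\rangle=\beta_a+O(r),\qquad\beta_a=\tfrac12\big(f(p_a^+)-f(p_a^-)\big).\tag{4.5}$$
After rotating, let $b$ have components $\beta_a(|b_a|^2+H^2)^{-1/2}$, which are bounded, and put $e=f-b\cdot\Phi$. Then $\langle de,dy\rangle=O(H)$. Hence $|de|_c\le C$ and $|\nabla_c^2e-\nabla^2f|\le CB/H$.

For $f=w'$, this shows that $A$ is bounded by a $g_c$-majorant of scale $H/C$ and slope $C$. Add $\delta$ times that majorant to the previous one, and call the sum $A_c$. It has slope $O(\delta)$, and all the functions $f$ are adapted with constant $m^C$.

*Weight and support.* For $f=\Psi$, (4.5) reads $\langle d\Psi,dy_a\rangle=e_a+O(r)$. Therefore $|\sum\zeta_ae_a|\le C|\sum\zeta_ab_a|+CH|\zeta|$ for all $\zeta$. Taking determinants gives $\mathrm{wt}(c)\le C\prod H/|e_a|$. By (4.1), the total weight is at most $m^C$.

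If a linear functional $l$ is bounded by 1 on $E+B_H$, the same formula gives $|d(l\Psi)|_c\le C/H$ and $\|l\Psi\|_c\le m^C/H$. So $\psi_c$ and its neighbours have $[\,\cdot\,]_{g_c,H}\le m^C$. Also, a path from $\operatorname{supp}\psi_c$ needs $g_c$-length at least $\delta H/C$ to leave $V$.

On the other hand, join two points of $\operatorname{supp}\psi_c$ by a $g$-geodesic. It stays in $V$ by Lemma 4.3. Let $\Delta$ denote the increment between its ends. Flatness at level $r_0$ gives
$$\Delta\iota=\sum\zeta_ab_a+O(r_0)\ \text{ with }|\zeta|\le C/m,\qquad\Delta y_a=\langle b_a,\Delta\iota\rangle+O(r_0^2).$$
The squared $g_c$-length of the geodesic is therefore at most
$$d^2-|\Delta\Phi|^2\le d^2-2\zeta\cdot\Delta y+\sum(|b_a|^2+H^2)\zeta_a^2\le Cr_0^2.$$
Since $r_0=\delta^2H$, a single ball satisfies the covering condition of Definition 3.1.

*Conclusion.* Enumerate the cores and perform the construction for each in turn. Put $\phi_c=\psi_c\prod_{c'<c}(1-\psi_{c'})$. The factors from earlier cores form a function of fixed norm, to which (3.4) applies. Thus all constants for the $l$-th core are at most $m^{C_l}$. Choose its parameter $h$ so small that they are at most $H^{-\epsilon}$, that heights and slopes are at most $\theta$, and that $\sum\mathrm{wt}(c)H^\epsilon\le2^{-l}\theta$. By compactness, finitely many cores suffice. ∎

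## 5. Cells of prescribed height

**Proposition 5.1.** *Let $\epsilon$ be small and $L\ge L_0(n,\epsilon)$. Let $(U,g,\phi)$ be an $(L,\eta)$-patch of scale 1 with $\eta\le\frac14$ and majorant $A$, and let $\|f_0\|_1,\dots,\|f_n\|_1\le L$.*

*Then $\phi=\sum\phi_c$ for finitely many cells of height at most $L^{-1/\epsilon}$, constant $L^C$, slope $\eta+1/L$ and total weight at most $L^C$. The $f_a$ are adapted to them, and $(\Phi_a/\lambda_a)$ is a $g_c$-frame of scale $H_c/L^C$ and slope $1/L$. Moreover, there are tensors $A_c'\ge0$ with*
$$A_c\ge A+A_c',\qquad|R_c-R|\le\det{}_2A_c',\qquad|\nabla_c^2f-\nabla^2f|\le|df|_cA_c'.\tag{5.1}$$
*The exponent $C$ does not depend on $\epsilon$.*

*Proof.* We alternate Lemma 3.2 and Proposition 4.1, and return to $g$ at the end.

*Step 1: models.* A *model* of height $H$ and constant $J$ is an open subset of $U$, identified with a ball $B(o,2H)$ of a complete manifold $(M',\gamma)$ with $\sec\ge-H^{-2}$. It carries a $\gamma$-majorant $B\ge\gamma/2H$ of scale $H$ and slope 1, a function $\psi$, and a map $Y$ with at most $J$ components. The potential $w$ of $A$ and the $f_a$ are among these components. We require the following, for a constant quadratic form $Q$ and a constant vector $a_*$.

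(a) $g=\psi\gamma+Q(dY,dY)$ and $\gamma/J\le g\le J\gamma/H$. Each of $|Q|$, $|dY|_g$, $|\psi|$, $H\|\psi\|_B$ is at most $J$.

(b) $\|a\cdot Y\|_B\le J\big(|a|+\inf|d(a\cdot Y)|_\gamma\big)$ for all $a$.

(c) $|\nabla_\gamma^2f-\nabla^2f|\le|df|_\gamma\big(J\gamma/H-\nabla^2(a_*\cdot Y)\big)$ for all $f$, and $|a_*|\le J$.

The weight of the model is $\sup\mathrm{vol}_\gamma/\mathrm{vol}_g$. By Lemma 3.2, $\phi$ is divided among at most $L^C$ models with $J$ and $1/H$ at most $L^C$.

*Step 2: refinement.* Rescale a model to $H=1$, and apply Proposition 4.1 to $\gamma$ and $B$ with a small fixed $\theta$. By Gromov compactness, its conclusion holds for every individual manifold, with heights bounded below in terms of $n$ and $\epsilon$.

Let $c$ be one of the cells, with constant $L_c$, and apply Lemma 3.2 to it. We obtain at most $L_c^C$ balls, with metric $\gamma'$, height $H'$, majorant $B'$ and centre $o'$. On each,
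$$\gamma=\psi'\gamma'+Q'(dY',dY'),\qquad Y'=(\Phi,w_c),$$
where $w_c$ is the potential of $A_c$ and we arrange that $Y'(o')=0$. We claim that these balls are models with constant $L_c^CJ$.

Put $\psi_0=(\psi-\psi(o'))/J$. The identity $\psi_0\,dy^2=d(\psi_0y)\,dy-\frac12d\psi_0\,d(y^2)$ gives (a), with factor $\psi\psi'$ and with the map
$$\big(Y,\ \psi_0,\ Y',\ \psi_0Y',\ Q'(Y',Y')\big).$$
The functions $\psi_0$ and $Y'$ have $B'$-norm at most $L_c^CH'^{-1/2}$, and hence size at most $L_c^CH'^{1/2}$. So the last two entries have $B'$-norm at most $L_c^C$.

For (b), let $f$ be a combination of the new components with coefficient vector $\tilde a$, and let $a\cdot Y$ be its first part. By (b) for the old model, at any point $x$,
$$\|a\cdot Y\|_B\le T:=L_c^CJ\big(|\tilde a|+|df|_{\gamma'}(x)\big).$$
All functions with $B$-norm at most 1 are adapted. Hence $f=\zeta\cdot\Phi+e$ with $\|e\|_{B'}\le L_c^CT$. Evaluating (3.3) at $x$ gives the same bound for $\|\zeta\cdot\Phi\|_{B'}$.

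For (c), combine (3.2) and Lemma 3.2 to get
$$|\nabla_{\gamma'}^2f-\nabla_\gamma^2f|\le|df|_{\gamma'}\big(L_c^C\gamma'/H'-C\nabla_\gamma^2w_c\big).$$
By (c) for the old model, $\nabla_\gamma$ can be replaced by $\nabla$ on both sides, at the cost of adding a multiple of the old tensor. Since $\gamma\le L_c^C\gamma'/H'$, the claim follows.

By (3.4), the norms of the pieces of $\phi$ also grow by at most $L_c^C$. The sum of $\mathrm{wt}\cdot H^{C\epsilon}$ over all models does not increase. Refine each model until its height first drops below $L^{-1/\epsilon}$. Since $L_c\le H_c^{-\epsilon}$, the final constants, the norms of the pieces of $\phi$, and the total weight are all at most $L^C$.

*Step 3: from a model to a cell.* Rescale a final model to $H=1$. Enlarge $B$ so that it also controls the Hessian of the piece of $\phi$. Fix constants $C_0\ll C_1$ which are large compared with the exponents $C$ in this step.

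Rotate $Y$ so that $\langle dY,dY\rangle_\gamma(o)$ is diagonal, with entries $\nu_a^2$. At most $n$ of them are non-zero. We can therefore find $\Gamma\ge\max(J,L)$, bounded by a fixed power of $L$, such that no $\nu_a$ lies between $\Gamma$ and $\Gamma^{C_1}$. Write $Y=(Y_1,e)$, where $Y_1$ collects the components with large $\nu_a$. By (b), the maps $e$ and $\nu^{-1}Y_1$ have $B$-norm at most $\Gamma^C$. Also by (b), the Gram matrix of $\nu^{-1}Y_1$ is at least $\Gamma^{-C}$ everywhere.

Each unit vector $\zeta$ thus equals $dY_1(v)$ for some $v$ with $|v|_\gamma\le\Gamma^{C-C_1}$. Since $g(v,v)\ge J^{-2}$, the block $Q_{11}$ is at least $\frac12J^{-2}$. Completing the square, we obtain
$$g=Q_{11}(dx,dx)+g_1,\qquad x=Y_1+Q_{11}^{-1}Q_{12}e,\qquad g_1=\psi\gamma+Q''(de,de).$$
The map $t=\nu^{-1}x$ satisfies the same bounds as $\nu^{-1}Y_1$. On $\ker dt$ we have $g_1=g\ge\gamma/J$. Hence $g_0=g_1+\Gamma^Cdt^2$ agrees with $\gamma$ up to a factor $\Gamma^C$. Computing Christoffel symbols gives $|\nabla_{g_0}^2f-\nabla_\gamma^2f|\le\Gamma^C|df|_\gamma B$.

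Now $g=g_0+\mathsf S(dt,dt)$ with $\mathsf S\ge\nu^2/4J^2$. Put
$$K=\Gamma^{C_0},\qquad g_c=g_0+K^2dt^2.$$
Apply (2.1) to pass from $g_0$ to each of $g$ and $g_c$. In both cases $\mathsf N=\langle dt,dt\rangle_{g_0}^{-1}+O(\Gamma^CK^{-2})$. With $\kappa=\Gamma^CK^{-2}$, we obtain
$$|\nabla_c^2f-\nabla^2f|\le\kappa|df|_\gamma B,\qquad|R_c-R|\le\kappa\det{}_2B,\qquad|df|_c^2\le\big|df|_{\ker dt}\big|_g^2+\kappa|df|_\gamma^2.\tag{5.2}$$
For $f=t$, (2.1) reads $\nabla^2t=\mathsf S^{-1}\mathsf N\,\nabla_{g_0}^2t$, and similarly for $g_c$. Hence
$$|\nabla^2x|\le\kappa B,\qquad|\nabla_c^2t|\le\kappa B,\qquad K^2\langle dt,dt\rangle_c=1+O(\kappa).\tag{5.3}$$

We must still bound $B=\gamma-\nabla_\gamma^2w_B$ by a $g_c$-majorant. By (c), $B\le2J\gamma-\nabla^2(w_B+a_*\cdot Y)$. Write $w_B+a_*\cdot Y=b\cdot x+w'$ with $|b|,|dw'|_\gamma\le\Gamma^C$. Then (5.2) and (5.3) give
$$B\le\Gamma^Cg_c-\nabla_c^2w'+\Gamma^C\kappa B.$$
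Absorbing the last term, we see that $B$ is bounded by a $g_c$-majorant of scale $\Gamma^{-C}$ and slope $\Gamma^C$. Let $A_c'$ be $\Gamma^C/K$ times this majorant. Since $|df|_\gamma\le\Gamma^CK|df|_c$, it satisfies the last two inequalities of (5.1). It also makes $Kt$ a frame.

Similarly, write $w=b\cdot x+w''$, where $w''$ is a combination of the components of $e$. On $\ker dt$ we have $dw''=dw$, so $|dw''|_c\le\eta+\Gamma^C/K$ by (5.2). In the original scale $g\le J\gamma/H$. Thus $A$ is bounded by a $g_c$-majorant with potential $w''$, plus $A_c'$. This yields $A_c$, of slope at most $\eta+1/L$.

Finally, diagonalize $g-g_c=(\mathsf S/K^2-1)(Kdt,Kdt)$ to obtain $\Phi$ and the $\lambda_a$. The bound $\lambda_a\le L^CH^{-1/2}$ follows from (a). The maps $x$ and $\Phi$ differ by a matrix which is bounded, together with its inverse, by $\Gamma^C$. So the $f_a$ are adapted. The metrics $g_c$ and $\gamma$ agree up to a fixed power of $L$, which gives the covering condition and the bound on the weights. ∎

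## 6. Uniform bounds

An *$(L,\eta)$-datum of degree $k$* consists of an $(L,\eta)$-patch of scale 1, a profile of class $L$, and functions $W,f_1,\dots,f_k$ with $\|\cdot\|_1\le L$. Its *value* is $Z(g,W,P;\phi)[df_1^2,\dots,df_k^2]$. Put $\eta_n=2^{-n}10^{-4}$.

**Theorem 6.1.** *There is $p=p(n)$ such that every $(L,\eta_n)$-datum of dimension $n$ has value at most $L^p$ in absolute value.*

Dividing $g$ by $H^2$, and $W$ and the $f_a$ by $H$, divides the value by $H^k$. Insertions $df\,df'$ reduce to squares by polarization.

### 6.1. Reduction to level sets

**Lemma 6.2.** *Let $c$ be a cell of height $H$, constant $L$ and slope $\eta$. Let $P$ have class $L$, and let $W,f_1,\dots,f_k$ be adapted, with $k\ge1$. Then*
$$Z(g,W,P;\phi_c)[df_1^2,\dots,df_k^2]=\beta\int_{\mathbb R^k}Z(g|_{\{x=t\}},W,\tilde P;\phi_c)\,dt+O\big(L^C\,\mathrm{wt}(c)\,H^{1/4}\,\Sigma\big).$$
*Here $\Sigma$ is the supremum of the absolute values of $(L^C,\eta)$-data of degree $k$ on $(V,H^{-2}g_c,\phi_c)$. The map $x$ is the orthogonal projection of $\Phi$ to a $k$-plane in the span of the coordinates with $\lambda_a\ge H^{-1/4}$, and $0\le\beta\le L^C$. The plane, $\beta$ and $\tilde P$ depend only on $P$, the $\lambda_a$, $H$ and the vectors $b$.*

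*Proof.* Write $W=b_0\cdot\Phi+e_0$ and apply Lemma 2.1 ii). By (3.3), the integrand vanishes unless $|\xi+b_0|_c\le L^C$. This set has volume at most $L^C\mathrm{wt}(c)$, and on it $\|W+\xi\cdot\Phi\|_c\le L^C$. By scaling, each insertion $df\,df'$ contributes a factor $H\|f\|_c\|f'\|_c$ to the bound $\Sigma$.

Call a coordinate *long* if $\lambda_a\ge H^{-1/4}$. Write $f_a=b_a\cdot\Phi+e_a$, where $b_a$ has only long components. Then
$$\|b_a\cdot\Phi\|_c\le L^CH^{-1/2},\qquad\|e_a\|_c\le L^CH^{-1/4}.$$
All terms involving some $e_a$ therefore belong to the error. The remaining insertion equals $\beta[dx_1^2,\dots,dx_k^2]$. Here $\beta=|b_1\wedge\dots\wedge b_k|^2$, and $x$ is the projection of $\Phi$ to the span of the $b_a$. If $\beta=0$, we are done.

Otherwise, decompose $\xi=\xi'+\xi''$ along this span and its orthogonal complement. On the support of the integrand, $|\xi'+b_0'|\le L^CH^{1/4}$. We may therefore replace $|\xi'|^2$ by $|b_0'|^2$ in the profile, with an admissible error. Integration over $\xi'$ by Lemma 2.1 iii) now gives
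$$\beta\iint Z\big(g_c|_{\{x=t\}},\ W+\xi''\cdot\Phi,\ P_j(\cdot+\tfrac12|b_0'|^2+\tfrac12|\xi''|^2);\ \phi_c\big)\,d\xi''dt.\tag{6.1}$$
By Lemma 2.1 ii) on the level sets, this is the stated term, with $\tilde P=P_k(\cdot+\frac12|b_0'|^2)$. ∎

The next estimate serves only to terminate a recursion.

**Lemma 6.3.** *Suppose that an $(L,10^{-4})$-datum satisfies $|R|\le\det_2A$. Suppose also that each enlarged covering ball lies in a chart in which $|\nabla^2f-\partial^2f|\le|df|A$ for all $f$. Then its value is $O(L^C)$.*

*Proof.* Put $\eta=10^{-4}$. After subdividing and rescaling, we work on a relatively compact unit ball on which $\int A\le4\eta$ along every geodesic of length at most 2.

Let $y$ be a non-constant affine function of the coordinates, and let $S(x,r)$ be the maximum of $|dy|$ on $\bar B(x,r)$. Integrating $\nabla^2y$ along geodesics from $x$ bounds the oscillation of $y$ on $B(x,2r)$ from above. Integrating it along a geodesic which starts in the direction $\nabla y$ bounds the oscillation from below. Together these give
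$$S(x,r)\le4|dy|(x)+20\eta\,S(x,2r).$$
Let $d(x)$ be the distance to the boundary. Let $r(x)\le d(x)/10$ be maximal with $S(x,r(x))\le5|dy|(x)$. If the positive number $\inf r/d$ were less than $\frac1{10}$, take an almost minimizing point $x$. Then $r\ge\frac23r(x)$ on $B(x,2r(x))$, so $S(x,2r(x))\le125|dy|(x)$. This gives $5\le4+2500\eta$, which is false.

Hence, on a ball of definite size, $g$ agrees with a constant metric up to a factor $C$. We may thus work on a coordinate ellipsoid. There $\frac12A\le\lambda g-\partial^2w$, so $A$ is bounded by the coordinate Hessian of a Lipschitz convex function. The same then holds for the other majorants of the datum. By Lemma 2.1 i), the integrand is at most $L^C\det\partial^2v$ for a convex $L^C$-Lipschitz function $v$. The integral of $\det\partial^2v$ is the volume of its gradient image. ∎

### 6.2. Proof of Theorem 6.1

The case $n=0$ is trivial. Assume the theorem in lower dimensions. We may take $L$ large.

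*Degree $k\ge1$.* Apply Proposition 5.1, and then Lemma 6.2 to each cell. The level sets in (6.1) are those of a frame. By Lemma 3.3 and induction, the integrand is bounded by a fixed power of $L$.

Let $\omega\le L^CH^{-k/2}$ be the $|\cdot|_c$-volume of a Euclidean unit cube in the $k$-plane. The integrand in (6.1) is supported on a set of $\xi''$ of volume at most $L^C\mathrm{wt}(c)\,\omega$, and on a set of $t$ of volume at most $L^CH^k\omega$. So the main terms add up to at most $L^q$, where $q$ depends only on $n$. We conclude that
$$|\text{value}|\le L^q+L^{C-1/4\epsilon}\sup|\text{value of a descendant}|.\tag{6.2}$$
The *descendants* are the $(L^C,\eta+1/L)$-data on the rescaled cells.

Iterate this. In generation $l$ the constant is $L_l=L^{C^l}$. The slopes stay below $\frac32\eta_n$, so all level sets have slope at most $\eta_{n-1}$.

Let $g_l$ and $A_l$ be the metric and majorant of a descendant in the original scale, and let $H_l$ be the product of the heights. The inequalities (5.1) add up along the generations, so that
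$$|R_l-R|\le\det{}_2A_l,\qquad|\nabla_l^2f-\nabla^2f|\le|df|_lA_l,\qquad g\le L_l^Cg_l/H_l.$$
Near $\operatorname{supp}\phi$, the curvature of $g$ and its Christoffel symbols in a finite atlas are bounded by a constant $C_U$. After adding $C_Ug$ to $A_l$ and subdividing, Lemma 6.3 applies. It bounds the values in generation $l$ by $C_U'L_l^C$, with $C_U'$ independent of $l$.

Let $p$ exceed both $q$ and this last exponent. Let $s_l$ be the supremum of $|\text{value}|/L_l^p$ in generation $l$. For small $\epsilon$, (6.2) gives $s_l\le1+\frac12s_{l+1}$. Since the sequence $s_l$ is bounded, $s_0\le2$.

*Degree 0.* Let $X$ be a pointed limit of manifolds with $\sec\ge-1$, and let $\theta>0$. Cover $\bar B(o,1)$ by balls $B(p_l,r_{p_l})$, $l\le J$, as in (A2). Choose $r\le\theta/J$ much smaller than their radii and the mutual distances of the $p_l$. On nearby manifolds let $u_l=d_{p_l}^2$. Let $\psi_l$ be a standard cutoff which equals 1 on $\{u_l\le r^2\}$ and is supported in $B(p_l,2r)$. A function supported in $\bar B(o,1)$ splits as
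$$\phi=\sum\phi(p_l)\psi_l+\sum(\phi-\phi(p_l))\psi_l+\sum\phi_l',\tag{6.3}$$
where $|du_l|\ge r$ on the support of $\phi_l'$. By Gromov compactness, finitely many such patterns serve all manifolds.

Now fix $g,W,P$ and a ball from Lemma 3.2. Consider all functions $\phi$ supported in a $\gamma$-ball $\bar B(x,s)$ with $s\le H$ and $B(x,2s)\subset B(o,3H)$, and normalized by $[\phi]_{\gamma,s}\le1$. Let $T$ be the supremum of $|Z(g,W,P;\phi)|$ over them. It is finite because the integrand is smooth.

Rescale to $s=1$ and use (6.3). For $\psi_l$ and $\phi_l'$, deform $W$ to $W+au_l$ with $a=C_\theta L^C$. By Lemma 2.1 iv) and the case of degree 1, this changes the integral by at most a fixed power of $C_\theta L$. After the deformation, the integral of $\phi_l'$ vanishes. That of $\psi_l$ equals $P(0)\chi(\{u_l\le r^2\})$, which is bounded by (A2).

The remaining terms satisfy $[(\phi-\phi(p_l))\psi_l]_{2r}\le Cr$. Hence $T\le(C_\theta L)^C+C\theta T$. Choosing $\theta$ small completes the proof. ∎

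## 7. Identification of the limit

### 7.1. Vanishing of the Morse integrals

We work under the hypotheses of Theorem C ii), and omit the indices $i,\alpha$ on matched functions.

**Lemma 7.1.** *Let $x$ be a matched frame near $p\in X$, of fixed scale and sufficiently small slope $\delta$, and let $u=d_p^2$. After decreasing $r_p$, the following holds for $r\le r_p/C$, large $i$ and $|t-x(p)|\le\delta r$. On the annulus $r\le d_p\le r_p$, the gradient of $u$ along $\{x=t\}$ has length at least $r$. Moreover,*
$$\chi(\{x=t,\ u\le r^2\})=F^\alpha(p).$$

*Proof.* Along a shortest geodesic from a point of the annulus to $p$, the derivative of $x$ varies by at most $3\delta$. Its mean is $O(\delta)$. So the geodesic starts almost tangent to the level set, and (A2) gives the gradient bound.

Put $D=\{u\le r^2\}$ and $D'=\{u\le Cr^2\}$, and let $D_t,D_t'$ be their intersections with the level set. The inclusions $D\subset D'$ and $D_t\subset D_t'$ are homotopy equivalences. The map (3.1) sends $D$ into $D_t'$ and is homotopic in $D'$ to the inclusion. Its restriction to $D_t$ is homotopic in $D_t'$ to the inclusion, by letting $\beta\to0$. Hence $D_t$ and $D$ have the same homology. ∎

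**Proposition 7.2.** *Let $W,f_1,\dots,f_k,\phi$ be matched, with $\phi$ supported as in Theorem C ii). Then for every profile,*
$$\sum_\alpha c_\alpha Z(g,W,P;\phi)[df_1^2,\dots,df_k^2]\longrightarrow0.$$

*Proof.* We use downward induction on $k$; the case $k>n$ is trivial. We may pass to subsequences freely.

*Step 1.* Let $x$ be a matched frame with $k$ components and small slope near the support of $\phi$. We claim that
$$I(\phi,W)=\sum_\alpha c_\alpha\int Z(g|_{\{x=t\}},W,P;\phi)\,dt\longrightarrow0.$$
For $k=0$, this is the proposition.

By Lemma 2.1 iii) and iv), $I(\phi,W+u)-I(\phi,W)$ is an integral of expressions of degree $k+1$ over a bounded set of parameters. It tends to zero for every matched $u$, by induction, Theorem 6.1 and dominated convergence.

Fix $t_0$ and $\theta>0$. In $X$, cover the part of $\{x=t_0\}$ in the limit support of $\phi$ by $J$ balls as in Lemma 7.1, and choose a small $r\le\theta/J$. Let $\beta$ be a function supported sufficiently near $t_0$, and multiply the decomposition (6.3) by $\beta(x)$.

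For the terms $\phi_l'$ and $\psi_l$, add a large multiple of $u_l$ to $W$. The integral of $\beta(x)\phi_l'$ then vanishes. By Lemma 7.1, that of $\beta(x)\psi_l$ becomes
$$P(0)\sum_\alpha c_\alpha F^\alpha(p_l)\int\beta=0.$$
By Lemma 3.3 and Theorem 6.1, each remaining term is at most $Cr\int|\beta|$, with $C$ independent of $r$ and $t_0$. Thus $\limsup|I(\beta(x)\phi,W)|\le C\theta\int|\beta|$. A partition of unity in $t$ proves the claim.

*Step 2.* Let $k\ge1$. After localizing and rescaling, $\phi$ is supported in $B(o,1)$ and $\bar B(o,2)\subset\Omega$. We may assume that the potentials of the majorants of $W$ and the $f_a$ converge. Apply Proposition 4.1 to all the sequences together, and then Lemma 6.2 to each $\phi\phi_c$. By Theorem 6.1, the errors add up to at most
$$C\sum_c\mathrm{wt}(c)H_c^{1/4-C\epsilon}\le C\theta$$
when $\epsilon$ is small. The main terms have the same $\beta$ and $\tilde P$ in all the sequences, and their maps $x$ are matched.

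It remains to check that each $x$ is a $g$-frame of small slope. Let $G=\langle d\Phi,d\Phi\rangle_c$. For a unit vector $b$ with long components, put $\zeta=(1+G)^{-1}b$. By (3.3), $b\cdot\zeta\le L_c^2H_c^{1/2}$ and $|\zeta|_c\le L_c^2H_c^{1/4}$. Then (2.1) gives
$$|d(b\cdot\Phi)|^2=1-b\cdot\zeta,\qquad|\nabla^2(b\cdot\Phi)|=|\zeta\cdot\nabla_c^2\Phi|\le L_c^3H_c^{1/4}A_c.$$
By (3.2), $A_c$ is bounded by a $g$-majorant of slope 1. So Step 1 applies, and the main terms tend to zero. Finally, let $\theta\to0$. ∎

*Proof of Theorem C.* The metric $dt^2+\cosh^2t\,g$ on $\mathbb R\times M$ is complete and has $\sec\ge-1$. Its curvature tensor is $\cosh^2t\,(R-\frac12\sinh^2t\,g^2-g\,dt^2)$. By (1.1), its Gauss–Bonnet measure is
$$-\sum_l\frac{(-1)^l(2l+1)!}{2^l\,l!\,(2\pi)^{l+1}}\cosh t\,\sinh^{2l}t\ dt\otimes\Lambda_{2l+1}^M.$$
The coefficients do not depend on $\dim M$, and the functions of $t$ are linearly independent. For odd $k$ there is therefore a fixed compactly supported $\beta$ such that $\int\phi\,d\Lambda_k^M$ is the integral of $\beta(t)\phi$ against this measure. For even $k$, first replace $M$ by $\mathbb R\times M$, which raises the index by one.

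Both constructions preserve convergence and matched functions. By interleaving, the new Euler function is the pull-back of the old one. Now i) follows from Theorem 6.1 by scaling, and ii) is the case $k=0$, $W=0$ of Proposition 7.2. ∎

Applying ii) to two subsequences shows that $\int\phi\,d\Lambda_k$ converges along every sequence which has an Euler function.

### 7.2. The top degree on an extremal subset

**Proposition 7.3.** *Let $X$ be compact, and suppose that $F=\sum c_\alpha F^\alpha$ vanishes outside an extremal subset $E$ of dimension at most $k$. Then $\sum c_\alpha V_k(M_i^\alpha)\to\int_EF\,d\mathcal H^k$.*

*Proof.* For a smooth function $\phi$ of squared distances, put $\mu(\phi)=\lim\sum c_\alpha\int\phi\,d\Lambda_k$, and let $[\phi]_r$ refer to the lifts of $\phi$. By Theorem C, $\mu$ is supported on $E$, and $|\mu(\phi)|\le Cr^k[\phi]_r$ on balls of radius $r$.

By [F2, F3], $\mathcal H^k(E)<\infty$, and $\mathcal H^k$-almost every $p\in E$ has the following properties. The tangent cone is $T_pX=\mathbb R^k\times Y$ for a cone $Y$ with vertex $o$, and $T_pE=\mathbb R^k\times\{o\}$. Small neighbourhoods of $p$ in $E$ are almost isometric to open subsets of $\mathbb R^k$. We may also assume that $F|_E$ is constant near $p$. We claim that at such a point
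$$\mu(\phi)=\int_EF\phi\,d\mathcal H^k+o(r^k),\tag{7.1}$$
uniformly for $\phi$ supported in $B(p,r)$ with $[\phi]_r\le1$.

Given $r_l\to0$ and such functions $\phi_l$, rescale by $1/r_l$. Choose diagonal sequences which converge to $T_pX$, have Euler functions, and approximate $r_l^{-k}\mu(\phi_l)$. By interleaving, the combined Euler function equals $F(p)$ on $T_pE$. It vanishes elsewhere, by Lemma 2.1 v) and Proposition 7.2 applied to balls disjoint from $E$.

Cover $T_pE$ by balls of equal small radius and apply Theorem C. This shows that the limit functional is bounded by $C\sup|\phi|$ on matched functions with fixed support. It therefore suffices to compute it on smooth functions of squared distances.

Distances to far points in the $\mathbb R^k$-directions give a frame $x$ on larger and larger balls. Its scale tends to infinity and its slope tends to zero. As potential one takes the sum of the distances to these points and to the opposite ones. By (3.1), the level sets $\{x=0\}$ converge to $Y$ in their intrinsic metrics. The constructions of Lemmas 3.2 and 3.3 turn them into complete manifolds $N^\alpha$ with $\sec\ge-1$, changing the metric by a factor $1+o(1)$ on bounded sets.

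By Lemma 7.1, the products $\mathbb R^k\times N^\alpha$ have the same combined Euler function as the diagonal sequences. By Theorem C they have the same limit functional. Their $k$-th curvature measure is $dt\otimes\Lambda_0^{N^\alpha}$.

The combination of the measures $\Lambda_0^{N^\alpha}$ tends to a multiple of $\delta_o$. To find it, take a cutoff equal to 1 near $o$, and deform $W$ from 0 to a large multiple of $d_o^2$. The variation is supported away from $o$, so it tends to zero by Proposition 7.2. By Lemma 2.1 v), the multiple is $F(p)$. This proves (7.1).

Given $\theta>0$, cover the exceptional points of $E$ by balls with $\sum r_l^k\le\theta$ whose enlargements carry $\mathcal H^k|_E$-measure at most $\theta$. Cover the other points by balls with $\sum r_l^k\le C$, so small that the error in (7.1) is at most $\theta r_l^k$ on their enlargements. Pass to a finite subcover, and then to disjoint balls whose triples cover $E$.

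Order these balls by decreasing radius and form the partition $\psi_l\prod_{l'<l}(1-\psi_{l'})$, as in [HP]. Each ball meets boundedly many enlarged balls of each larger dyadic size. So each function in the partition has bounded norm at its own scale. Summing the estimates gives $|\mu(1)-\int_EF\,d\mathcal H^k|\le C\theta$. ∎

*Proof of Theorem A.* Let $\mathcal C$ be the finite-dimensional space of functions on $X$ which are constant on strata. Let $\mathcal R\subset\mathcal C$ be the span of all Euler functions. By Theorem C with $\phi=1$, the rule $F\mapsto\lim V_k(M_i)$ extends to a well-defined linear functional on $\mathcal R$.

On the subspace of functions supported on strata of dimension at most $k$, we have the functional $\int F\,d\mathcal H^k$. By Proposition 7.3, the two functionals agree on the intersection of their domains. So they have a common linear extension to $\mathcal C$. Averaging makes it invariant under the isometries of $X$. Define $V_k(S)$ as its value on the indicator function of $S$. For $k=0$ we may take $V_0(S)=\chi_c(S)$, by [F1, Theorem 1.3]. ∎

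*Proof of Corollary B.* Item i) follows from Theorem C i). For the other items, pass to subsequences with Euler functions. In ii), $F=1$ by Perelman's stability theorem; see [F1]. In iii), $F$ is the constant $\chi(F_i)$, and Theorem C compares $M_i$ with the constant sequence $X$. Item iv) is Proposition 7.3 with $E=X$. ∎
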